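\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\SB}{\text{SB}}
\newcommand{\cat}{{}^\smallfrown}

\begin{document}

\title[Preduals of $\ell_1$ with property $(u)$.]{On the isomorphic preduals of $\ell_1$ with Pe\l czy\'nski's property $(u)$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Banach space with property $(u)$ whose dual is isomorphic to $\ell_1$ must be isomorphic to $c_0$. This answers a question of Godefroy and Li. The proof is a descent through well-founded trees, and it also gives two characterizations of the subspaces of $c_0$. Using Tsirelson norms parameterized by trees, we further show that the class of separable Banach spaces with property $(u)$ is $\Pi^1_2$-complete.
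\end{abstract}
\maketitle

\section{Introduction.}

Let $X$ be a Banach space whose dual is isomorphic to $\ell_1$. What else do we need to know about $X$ in order to conclude that it is isomorphic to $c_0$? Something is certainly needed, since $X$ could be $C(K)$ for any countably infinite compact $K$, or a Bourgain--Delbaen space with no copy of $c_0$. Two sufficient conditions are classical. One is that $X$ embeds into a space with an unconditional basis (Rosenthal, see \cite{Ro1}). The other is that $X$ is an $M$-ideal in its bidual (see \cite{HWW}, Chapter III). Each of them implies Pe\l czy\'nski's property $(u)$ (the definitions are in Section \ref{background}). The following question comes from the work of G. Godefroy and D. Li on $M$-ideals (\cite{GL1}, \cite{GL2}).

\begin{problem}\label{problem}
Suppose that $X^*$ is isomorphic to $\ell_1$ and that $X$ has property $(u)$. Is $X$ isomorphic to $c_0$?
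\end{problem}

Godefroy, N. Kalton and G. Lancien later conjectured that a summable Szlenk index is enough for an isomorphic predual of $\ell_1$ to be $c_0$ (see \cite{GKL2}, Section 5). This fails: S. Argyros, I. Gasparis and P. Motakis built an asymptotic $c_0$ predual of $\ell_1$ which does not contain $c_0$. They presented their example as a step towards Problem \ref{problem} (see the introduction of \cite{AGM}), and we know of no later solution. We show that the answer is positive.

\begin{thm}\label{main}
A Banach space is isomorphic to $c_0$ if, and only if, it has property $(u)$ and its dual is isomorphic to $\ell_1$.
\end{thm}

Theorem \ref{main} follows from a result on subspaces of $c_0$. By \cite{GKL1}, a separable space embeds into $c_0$ exactly when its dual has an equivalent \emph{dual} norm which grows linearly in the direction of \emph{weak$^*$} null sequences (Theorem \ref{gkl} below). An isomorphism between dual spaces carries no information about weak$^*$ topologies, and this is the difficulty in Problem \ref{problem}. We prove that, under property $(u)$, every reference to the weak$^*$ topology can be removed from that criterion. The resulting condition on the norm is called $1$-AUC (Definition \ref{auc}). All subspaces of $\ell_1$ satisfy it.

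\begin{thm}\label{subspaces}
Let $X$ be a Banach space with separable dual. The following are equivalent.
\begin{enumerate}[(i)]
\item $X$ embeds isomorphically into $c_0$.
\item $X$ has property $(u)$, and $X^*$ has an equivalent $1$-AUC norm, which need not be a dual norm.
\item $X$ has the hereditary Dunford--Pettis property and a summable Szlenk index.
\end{enumerate}
\end{thm}

A descent through well-founded trees also appears in the work of B. M. Braga \cite{Br}. There, a Tsirelson norm is parameterized by a tree. A branch produces a copy of $c_0$, while on a well-founded tree one descends from the root until forced to stop, and then extracts vectors with disjoint supports. To prove Theorem \ref{subspaces} we go in the opposite direction, from spaces to trees. If $X$ does not embed into $c_0$, this is witnessed by countably many well-founded trees. These have only countably many nodes, whatever their orders, and so one element of $X^{**}$ can be made to see what happens at every node. In $\ell_1$ this amounts to choosing signs on almost disjoint supports. We apply property $(u)$ to that single element, and a descent gives a contradiction.

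The description of the subspaces of $c_0$ by trees is due to Kalton \cite{Ka}, who combined it with a tree version of the Schur property for spaces with unconditional decompositions. This is the closest earlier work that we know. A related criterion was given by O. Kurka (see \cite{Ku1}, Section 7). The principle that weakly unconditionally Cauchy series control the iterated oscillations of their sums on the dual ball goes back to \cite{HOR} and \cite{Ro2}.

Braga's method of parameterized Tsirelson norms gives the exact complexity of property $(u)$.

\begin{thm}\label{complexity}
The class of separable Banach spaces with property $(u)$ is $\Pi^1_2$-complete.
\end{thm}

Kurka proved that the isomorphism class of $c_0$ and the class of spaces which embed into $c_0$ are complete analytic (see \cite{Ku2} and \cite{Ku1}, respectively). Together with his results, our theorems give the following table.

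\bigskip
\begin{center}
\begin{tabular}{ll}
\hline
Class of separable Banach spaces & Complexity\\
\hline
Property $(u)$ & $\Pi^1_2$-complete\\
Property $(u)$ and dual isomorphic to $\ell_1$ & $\Sigma^1_1$-complete\\
Hereditary Dunford--Pettis and summable Szlenk index\ \ \ & $\Sigma^1_1$-complete\\
\hline
\end{tabular}
\end{center}
\bigskip

Section \ref{background} fixes the notation and states the results that we quote. The descent is carried out in Section \ref{sectionlemma}, and the element of $X^{**}$ is produced in Section \ref{sectiongeneric}. Theorems \ref{main} and \ref{subspaces} are proved in Section \ref{sectionmain}. Theorem \ref{complexity} is proved in Section \ref{sectioncomplexity}, which is independent of Sections \ref{sectionlemma}--\ref{sectionmain}.

\section{Background.}\label{background}

All Banach spaces are real, $B_X$ is the closed unit ball of $X$, and $\N=\{1,2,\dots\}$.

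A series $\sum_k y_k$ in $X$ is \emph{weakly unconditionally Cauchy} (wuC) if
\begin{equation}\label{phi}
\varphi(f)=\sum_k|f(y_k)|
\end{equation}
is finite for every $f\in X^*$. By the closed graph theorem, the seminorm $\varphi$ is then bounded on $B_{X^*}$. If $g\in\ell_1$ and $(g_n)$ is a bounded, coordinatewise null sequence in $\ell_1$, then
\begin{equation}\label{lone}
\|g+g_n\|_1=\|g\|_1+\|g_n\|_1+o(1).
\end{equation}
Hence, for every $f\in X^*$ and every weak$^*$ null sequence $(d_n)$ in $X^*$,
\begin{equation}\label{additive}
\varphi(f+d_n)=\varphi(f)+\varphi(d_n)+o(1).
\end{equation}

The space $X$ has \emph{property $(u)$} if, for every weakly Cauchy sequence $(x_n)$ in $X$, there is a wuC series $\sum_ky_k$ in $X$ such that $x_n-\sum_{k\leq n}y_k\to0$ weakly. By classical results of Pe\l czy\'nski, $c_0$ has property $(u)$, and the property passes to closed subspaces (see \cite{AK}, Section 3.5).

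The space $X$ has the \emph{hereditary Dunford--Pettis property} if all its closed subspaces have the Dunford--Pettis property. We only use the following equivalent form: every normalized weakly null sequence in $X$ has a subsequence equivalent to the unit vector basis of $c_0$ (see \cite{Ce}). H. Knaust and E. Odell proved that this implies property $(u)$ (see \cite{KO}).

For a weak$^*$ compact $K\subset X^*$, let $\iota_\eps K$ be what is left of $K$ after removing its relatively weak$^*$ open subsets of diameter at most $\eps$. The space $X$ has a \emph{summable Szlenk index} if the sums $\eps_1+\dots+\eps_n$ for which $\iota_{\eps_1}\cdots\iota_{\eps_n}B_{X^*}\neq\emptyset$ form a bounded set.

A \emph{tree} is a nonempty set $\theta\subset\N^{<\N}$ closed under taking initial segments. We write $|t|$ for the length of $t$, $s\preceq t$ if $s$ is an initial segment of $t$, and $t\cat n$ for $t$ followed by $n$. A tree is \emph{well-founded} if it has no infinite branch, and \emph{ill-founded} otherwise. A node with no proper extension in $\theta$ is \emph{terminal}. We call $\theta$ \emph{full} if $t\cat n\in\theta$ for every non-terminal $t\in\theta$ and every $n\in\N$.

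A \emph{weakly null tree} in $X$ is a family $(x_t)_{t\in\theta}$ in $B_X$, where $\theta$ is full and well-founded, $x_\emptyset=0$, and $(x_{t\cat n})_n$ is weakly null for each non-terminal $t$. For such a family we always write
$$\sigma_t=\sum_{s\preceq t}x_s.$$

Fix a free ultrafilter $\cU$ on $\N$, and let $\theta$ be full and well-founded. By well-founded recursion, a map $g$ from the terminal nodes of $\theta$ into a compact Hausdorff space has a unique extension to $\theta$ such that
$$g(t)=\lim_{n\to\cU}g(t\cat n),\quad\text{for every non-terminal }t.$$
We call it the \emph{$\cU$-extension} of $g$, and we denote its value at the root by $\lim_{t\to\theta}g(t)$. On $[0,\infty]$-valued maps, this limit is monotone, additive and positively homogeneous, and it commutes with truncation by a constant.

We will use the following three results.

\begin{thm}[\cite{GKL1}, Theorem 2.4]\label{gkl}
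Let $X$ be separable. Suppose that there is $c>0$ such that
$$\limsup_n\|f+d_n\|\geq\|f\|+c\limsup_n\|d_n\|,$$
for all $f\in X^*$ and all weak$^*$ null sequences $(d_n)$ in $X^*$. Then $X$ embeds isomorphically into $c_0$.
\end{thm}

\begin{thm}[\cite{JZ}]\label{jz}
An infinite dimensional $\mathcal L_\infty$-space which embeds isomorphically into $c_0$ is isomorphic to $c_0$.
\end{thm}

\begin{lemma}[\cite{GKL2}, Lemmas 2.5 and 4.3]\label{facts}
Let $X$ have separable dual.
\begin{enumerate}[(i)]
\item If $(d_n)$ is weak$^*$ null in $X^*$, there is a weakly null sequence $(x_n)$ in $B_X$ with $\liminf_nd_n(x_n)\geq\frac12\liminf_n\|d_n\|$.
\item If $X$ has a summable Szlenk index, there is $K_0$ such that, for every $k$, every weakly null tree indexed by $\N^{\leq k}$ has a terminal node $t$ with $\|\sigma_t\|\leq K_0$.
\end{enumerate}
\end{lemma}

Finally, $\Delta=\{0,1\}^\N$, and $\SB$ is the standard Borel space of closed subspaces of $C(\Delta)$. A subset of a standard Borel space is $\Pi^1_2$ if its complement is a Borel image of a coanalytic set. It is \emph{$\Pi^1_2$-complete} if, in addition, every $\Pi^1_2$ set is its preimage under some Borel map. We refer to \cite{Ke} for these notions.

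\section{A Lemma.}\label{sectionlemma}

Let $\sum_ky_k$ be a wuC series in $X$, with seminorm $\varphi$ as in \eqref{phi}. We say that the series \emph{detects} a weak$^*$ null sequence $(d_n)$ in $X^*$ if
$$\limsup_n\varphi(d_n)\geq\liminf_n\|d_n\|.$$
Both characterizations in Theorem \ref{subspaces} rest on the next lemma.

\begin{lemma}\label{descent}
Let $X$ have separable dual. Suppose that, for every countable family of weak$^*$ null sequences in $X^*$, there is one wuC series in $X$ which detects all of them. Then $X$ embeds isomorphically into $c_0$.
\end{lemma}

We first need Kalton's criterion \cite{Ka}. Since we state it with ultrafilters, we include its proof, which follows the renorming in \cite{GKL2}, Theorem 4.1. Define
$$K(X)=\sup\Big\{\lim_{t\to\theta}\|\sigma_t\|\ :\ (x_t)_{t\in\theta}\text{ is a weakly null tree in }X\Big\}\in[0,\infty].$$

\begin{prop}\textbf{(Kalton)}\label{kalton}
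If $X$ has separable dual and $K(X)<\infty$, then $X$ embeds isomorphically into $c_0$.
\end{prop}

\begin{proof}
Let $K=K(X)$. For $x\in X$, set
$$F(x)=\sup\lim_{t\to\theta}\|x+\sigma_t\|,$$
where the supremum runs over all weakly null trees. The function $F$ is even and convex. As $\theta=\{\emptyset\}$ is allowed, $\|x\|\leq F(x)\leq\|x\|+K$.

Let $x\in X$, and let $(z_n)$ be weakly null in $B_X$. For each $n$, take a weakly null tree $(x^n_t)_{t\in\theta_n}$ which attains $F(x+z_n)$ up to $1/n$. Join these trees below a new root, by setting $x_{(n)}=z_n$, and $x_{(n)\cat t}=x^n_t$ for $\emptyset\neq t\in\theta_n$. The result is a weakly null tree, so $F(x)\geq\lim_{n\to\cU}F(x+z_n)$. The same holds for every subsequence of $(z_n)$. Therefore,
\begin{equation}\label{flat}
\limsup_nF(x+z_n)\leq F(x).
\end{equation}

The set $W=\{x: F(x)<K+1\}$ is convex and symmetric, it contains the open unit ball, and it is contained in $(K+1)B_X$. Its gauge is thus an equivalent norm on $X$. The dual norm is $|f|=\sup_{x\in W}f(x)$, and $\|f\|\leq|f|\leq(K+1)\|f\|$.

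Let $f\in X^*$, let $(d_n)$ be weak$^*$ null, and put $a=\limsup_n\|d_n\|$. Pass to a subsequence along which $\|d_n\|\to a$. By Lemma \ref{facts}(i), there is a weakly null $(z_n)$ in $B_X$ with $\liminf_nd_n(z_n)\geq a/2$. If $x\in W$, then $x+z_n\in W$ for all large $n$, by \eqref{flat}. Hence
$$\limsup_n|f+d_n|\geq\limsup_n\,(f+d_n)(x+z_n)\geq f(x)+a/2.$$
Take the supremum over $x\in W$. We see that Theorem \ref{gkl} applies to the new norm, with $c=1/(2K+2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{descent}]
By Proposition \ref{kalton}, it is enough to rule out $K(X)=\infty$. So suppose that, for each $M\in\N$, there is a weakly null tree $(x_t)_{t\in\theta_M}$ with $\lim_{t\to\theta_M}\|\sigma_t\|\geq M$. The objects attached to $\theta_M$ depend on $M$, but we leave this out of the notation.

For a terminal $t\in\theta_M$, let $v(t)=\min\{\|\sigma_t\|,M\}$, and choose $f_t\in B_{X^*}$ with $f_t(\sigma_t)=\|\sigma_t\|$. Take the $\cU$-extensions of $t\mapsto v(t)\in[0,M]$ and of $t\mapsto f_t\in(B_{X^*},w^*)$. Notice that $v(\emptyset)=M$. For a non-terminal $t$, set
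$$d_{t,n}=f_{t\cat n}-f_t.$$
The triples $(f_{t\cat n},v(t\cat n),\|d_{t,n}\|)$ lie in a compact metrizable space, so their limit along $\cU$ is also the limit of a subsequence. That is, there is an infinite $N_t\subset\N$ such that, as $n\to\infty$ in $N_t$,
$$d_{t,n}\to0\text{ weak}^*,\qquad v(t\cat n)\to v(t),\qquad\text{and}\qquad\|d_{t,n}\|\text{ converges}.$$

As $M$ ranges over $\N$ and $t$ over the non-terminal nodes of $\theta_M$, we obtain countably many weak$^*$ null sequences $(d_{t,n})_{n\in N_t}$. Fix a wuC series which detects all of them. Let $\varphi$ be its seminorm, and let $C=\sup_{f\in B_{X^*}}\varphi(f)<\infty$. The number $C$ does not depend on $M$, so we may now fix $M>C+1$. For $t\in\theta_M$, define
$$\Phi(t)=v(t)+\varphi(f_t)-f_t(\sigma_t).$$
Then $\Phi(\emptyset)\geq M$, while $\Phi(t)\leq\varphi(f_t)\leq C$ for every terminal $t$.

\medskip
\textbf{Claim:} For each non-terminal $t\in\theta_M$, there is $n\in\N$ such that $\Phi(t\cat n)\geq\Phi(t)-2^{-|t|-1}$.
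\medskip

Let $n\to\infty$ in $N_t$. Since $(d_{t,n})$ is weak$^*$ null and $(x_{t\cat n})$ is a weakly null sequence in $B_X$,
\begin{align*}
f_{t\cat n}(\sigma_{t\cat n})-f_t(\sigma_t)&=d_{t,n}(\sigma_t)+f_t(x_{t\cat n})+d_{t,n}(x_{t\cat n})\\
&\leq\|d_{t,n}\|+o(1).
\end{align*}
By \eqref{additive}, $\varphi(f_{t\cat n})-\varphi(f_t)=\varphi(d_{t,n})+o(1)$. Therefore,
$$\Phi(t\cat n)-\Phi(t)\geq\varphi(d_{t,n})-\|d_{t,n}\|-o(1).$$
The series detects $(d_{t,n})_{n\in N_t}$, and the norms $\|d_{t,n}\|$ converge. So the upper limit of the right-hand side is nonnegative, and the claim follows.

Start at the root and apply the claim repeatedly. As $\theta_M$ is well-founded, we reach a terminal node $t$ after finitely many steps. At this node,
$$C\geq\Phi(t)\geq\Phi(\emptyset)-1\geq M-1,$$
which contradicts the choice of $M$.
\end{proof}

\section{One functional for countably many sequences.}\label{sectiongeneric}

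We now look for the series required by Lemma \ref{descent}. In this section we find an element of the bidual which will serve as its sum. No predual is involved at this stage.

\begin{defn}\label{auc}
The norm of a Banach space $Y$ is \emph{$1$-AUC} (asymptotically uniformly convex with power type $1$), with constant $c>0$, if the following holds. For every finite dimensional $F\subset Y$ and every $\eps>0$, there is a closed finite codimensional subspace $H\subset Y$ such that
$$\|y\|+c\|h\|\leq(1+\eps)\|y+h\|,\quad\text{for all }y\in F\text{ and }h\in H.$$
\end{defn}

This property clearly passes to closed subspaces.

\begin{lemma}\label{dualauc}
If $X$ is a closed subspace of $c_0$, then the norm of $X^*$ is $1$-AUC with constant $1$. In particular, this holds for the norm of $\ell_1$.
\end{lemma}

\begin{proof}
Let $(z_k)$ be dense in $X$, and let $H_k=\{z_1,\dots,z_k\}^\perp$. Suppose that, for some $F$ and $\eps$, none of the $H_k$ works. Then there are $f_k\in F$ and $h_k\in H_k$ with
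$$1=\|f_k\|+\|h_k\|>(1+\eps)\|f_k+h_k\|.$$
The sequence $(h_k)$ is weak$^*$ null. Let $g_k\in\ell_1$ be a norm preserving extension of $f_k+h_k$. After passing to a subsequence, $f_k\to f$ in norm and $g_k\to g$ weak$^*$. Then $g$ extends $f$, and \eqref{lone} gives
$$\|f_k+h_k\|=\|g\|_1+\|g_k-g\|_1+o(1)\geq\|f\|+\|f_k-f+h_k\|+o(1)=1+o(1),$$
a contradiction.
\end{proof}

\begin{lemma}\label{generic}
Let the norm of $Y$ be $1$-AUC with constant $c$. Let $\delta>0$, and let $(d_n)$ be a bounded sequence in $Y$ with $\|d_n-d_m\|\geq\delta$ for all $n\neq m$. Then
$$\big\{\xi\in B_{Y^*}:\ \limsup_n|\xi(d_n)|\geq c\delta/4\big\}$$
is comeager in $(B_{Y^*},w^*)$.
\end{lemma}

\begin{proof}
The set in question contains the intersection of the relatively weak$^*$ open sets
$$U_k=\{\xi\in B_{Y^*}:\ \xi(d_n-d_m)>c\delta/2\text{ for some }m>n\geq k\},\qquad k\in\N.$$
We check that each $U_k$ is dense. Let $\xi_0\in B_{Y^*}$, let $F\subset Y$ be finite dimensional, and let $0<\eps<1$. Take $H$ as in Definition \ref{auc}, and notice that $F\cap H=\{0\}$. As $Y/H$ is finite dimensional, there are $m>n\geq k$ and $h\in H$ with $\|d_n-d_m-h\|\leq\eps\delta$. In particular, $\|h\|\geq(1-\eps)\delta$. The formula
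$$\xi(y+\lambda h)=\frac{\xi_0(y)+c\lambda\|h\|}{1+\eps},\qquad y\in F,\ \lambda\in\R,$$
defines a functional of norm at most $1$ on $F\oplus\R h$. Extend it to an element $\xi\in B_{Y^*}$. Then $|\xi-\xi_0|\leq\eps$ on $B_F$, and
$$\xi(d_n-d_m)\geq\frac{1-\eps}{1+\eps}\,c\delta-\eps\delta.$$
So $\xi\in U_k$ once $\eps$ is small enough.
\end{proof}

\begin{prop}\label{onefunctional}
Suppose that $X^*$ has an equivalent $1$-AUC norm. Let $(d^j_n)_n$, $j\in\N$, be weak$^*$ null sequences in $X^*$. Then there is $\xi\in X^{**}$ such that
$$\limsup_n|\xi(d^j_n)|\geq\liminf_n\|d^j_n\|,\quad\text{for every }j\in\N.$$
\end{prop}

\begin{proof}
Let $Y$ be $X^*$ with an equivalent $1$-AUC norm, of constant $c$. After scaling, we may assume that this norm dominates the dual norm $\|\cdot\|$. Put $a_j=\liminf_n\|d^j_n\|$. Only the indices $j$ with $a_j>0$ matter. Since the dual norm is weak$^*$ lower semicontinuous,
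$$\liminf_m\|d^j_n-d^j_m\|\geq\|d^j_n\|,\quad\text{for every }n.$$
Hence $(d^j_n)_n$ has a subsequence which is $a_j/2$-separated in the dual norm, and so also in $Y$. By Lemma \ref{generic} and the Baire category theorem in the compact Hausdorff space $(B_{Y^*},w^*)$, some $\xi\in Y^*=X^{**}$ satisfies $\limsup_n|\xi(d^j_n)|\geq ca_j/8$ for all $j$. Multiply $\xi$ by $8/c$.
\end{proof}

\section{Characterizations of $c_0$ and of its subspaces.}\label{sectionmain}

\subsection{Subspaces of $c_0$.}

In the implication (iii)$\Rightarrow$(i) below, we merge countably many sequences into one by summing across them. A similar device is used in \cite{FOSZ} to pass from asymptotic models to asymptotic structure.

\begin{proof}[Proof of Theorem \ref{subspaces}]
(i)$\Rightarrow$(ii) and (iii). Subspaces of $c_0$ have property $(u)$, the hereditary Dunford--Pettis property and a summable Szlenk index. These facts are standard (see \cite{AK} and \cite{GKL2}). The assertion about $X^*$ is Lemma \ref{dualauc}.

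\medskip
(ii)$\Rightarrow$(i). Given countably many weak$^*$ null sequences in $X^*$, take $\xi\in X^{**}$ as in Proposition \ref{onefunctional}. Since $X^*$ is separable, Goldstine's theorem shows that $\xi$ is the weak$^*$ limit of a sequence in $X$. That sequence is weakly Cauchy. By property $(u)$, there is a wuC series $\sum_ky_k$ with
$$\xi(f)=\sum_kf(y_k),\quad\text{for all }f\in X^*.$$
Its seminorm satisfies $\varphi(f)\geq|\xi(f)|$, so the series detects all the given sequences. Now apply Lemma \ref{descent}.

\medskip
(iii)$\Rightarrow$(i). Let $(d^j_n)_n$, $j\in\N$, be weak$^*$ null sequences, and put $a_j=\liminf_n\|d^j_n\|$. By Lemma \ref{facts}(i), there are weakly null sequences $(z^j_n)_n$ in $B_X$ with $\liminf_nd^j_n(z^j_n)\geq a_j/2$. Let $(g_i)$ be dense in $X^*$, and let $K_0$ be given by Lemma \ref{facts}(ii).

Fix $k\in\N$. Given $j\leq k$ and $n_1,\dots,n_{j-1}$, all but finitely many $n\in\N$ satisfy
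\begin{enumerate}[(a)]
\item $n\geq k$, and $|g_i(z^j_n)|\leq k^{-2}$ for all $i\leq k$,
\item $|d^j_n(z^l_{n_l})|\leq k^{-2}$ and $|d^l_{n_l}(z^j_n)|\leq k^{-2}$, for all $l<j$.
\end{enumerate}
Take these $n$, in increasing order, as the possible values of $n_j$, and attach the vector $z^j_{n_j}$ to the corresponding node. This defines a weakly null tree indexed by $\N^{\leq k}$. So there are $n_1(k),\dots,n_k(k)$, successively satisfying (a) and (b), for which
$$u_k=\sum_{j=1}^kz^j_{n_j(k)}$$
has norm at most $K_0$.

By (a), $|g_i(u_k)|\leq1/k$ for $i\leq k$, so $(u_k)$ is weakly null. It therefore has either an absolutely summable subsequence or, by the hereditary Dunford--Pettis property, a subsequence equivalent to the unit vector basis of $c_0$. In both cases, $\sum_{k\in P}2u_k$ is wuC for some infinite $P\subset\N$. Let $\varphi$ be the seminorm of this series. For $k\in P$ with $k\geq j$, condition (b) gives
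$$\varphi\big(d^j_{n_j(k)}\big)\geq2d^j_{n_j(k)}(u_k)\geq2d^j_{n_j(k)}\big(z^j_{n_j(k)}\big)-\frac2k.$$
As $n_j(k)\geq k$, it follows that $\limsup_n\varphi(d^j_n)\geq a_j$ for every $j$. Lemma \ref{descent} finishes the proof.
\end{proof}

\subsection{Preduals of $\ell_1$.}

We can now solve Problem \ref{problem}.

\begin{proof}[Proof of Theorem \ref{main}]
The two conditions are clearly necessary. Conversely, suppose that $X$ has property $(u)$ and that $X^*$ is isomorphic to $\ell_1$. Then $X^*$ is separable, and it has an equivalent $1$-AUC norm by Lemma \ref{dualauc}. By Theorem \ref{subspaces}, $X$ embeds into $c_0$. Since $X^*$ is an $\mathcal L_1$-space, $X$ is an $\mathcal L_\infty$-space (see \cite{LR}). By Theorem \ref{jz}, $X$ is isomorphic to $c_0$.
\end{proof}

The theorem of Knaust and Odell quoted in Section \ref{background} now gives the following.

\begin{cor}
Up to isomorphism, $c_0$ is the only isomorphic predual of $\ell_1$ with the hereditary Dunford--Pettis property.
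\end{cor}

By \cite{GKL2}, Theorem 5.6, a space uniformly homeomorphic to a subspace of $c_0$ has a separable dual and a summable Szlenk index, and a space uniformly homeomorphic to $c_0$ has a dual isomorphic to $\ell_1$. So we also obtain two nonlinear statements.

\begin{cor}
Let $X$ be a Banach space.
\begin{enumerate}[(i)]
\item If $X$ has property $(u)$ and is uniformly homeomorphic to $c_0$, then $X$ is isomorphic to $c_0$.
\item If $X$ has the hereditary Dunford--Pettis property and is uniformly homeomorphic to a subspace of $c_0$, then $X$ embeds isomorphically into $c_0$.
\end{enumerate}
\end{cor}

\section{Descriptive complexity of property $(u)$.}\label{sectioncomplexity}

Theorem \ref{complexity} is proved in two steps. We first attach a space to each tree, so that property $(u)$ records the existence of a branch. We then glue continuum many of these spaces along the dyadic tree. Kurka followed this plan in \cite{Ku1} for the Schur and the Dunford--Pettis properties. Reflexive spaces have property $(u)$, so here the well-founded trees have to produce nonreflexive spaces.

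\subsection{A parameterized Tsirelson space.}

As in \cite{Br}, we extend a ground norm, and we let a tree decide which families are admissible. Our ground norm is the summing norm. The way in which the tree enters is that of \cite{Ku1}, which builds on a construction of Argyros and Deliyanni.

To a finite or infinite sequence $s=(s_1,s_2,\dots)$ in $\N$, associate the set
$$A_s=\{s_1,\ s_1+s_2,\ s_1+s_2+s_3,\ \dots\}.$$
For a tree $\theta$, let $\cM_\theta$ consist of the sets $A_s$ with $s\in\theta$, and of the nonempty sets $A\subset\N$ with $|A|\leq\min A$. For a finite $A\subset\N$, let $\cI(A)$ be the partition of $\N$ into intervals obtained by cutting between $m$ and $m+1$, for each $m\in A$. For $f\in c_{00}$ and an interval $I$, let $If$ be the restriction of $f$ to $I$. The \emph{range} of $f$ is the smallest interval containing its support. Define
\begin{align*}
|f|_{\theta,0}&=\max\Big\{\Big|\sum_{n\in I}f(n)\Big|:\ I\text{ is an interval}\Big\},\\
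|f|_{\theta,m+1}&=\max\Big\{|f|_{\theta,0},\ \frac12\max_{A\in\cM_\theta}\sum_{I\in\cI(A)}|If|_{\theta,m}\Big\}.
\end{align*}
These norms increase with $m$ and are bounded by the $\ell_1$-norm. Their limit satisfies
\begin{equation}\label{implicit}
|f|_\theta=\max\Big\{|f|_{\theta,0},\ \frac12\max_{A\in\cM_\theta}\sum_{I\in\cI(A)}|If|_\theta\Big\}.
\end{equation}
Let $D_\theta$ be the completion of $(c_{00},|\cdot|_\theta)$, and let $E_\theta$ be the completion of $c_{00}$ under
$$\|x\|_\theta=\sup\{\langle f,x\rangle:\ f\in c_{00},\ |f|_\theta\leq1\}.$$
The unit vectors $(e_n)$ form a normalized bimonotone basis in both spaces. On the span of $e_1,\dots,e_n$, both norms depend only on the nodes $s\in\theta$ with $A_s\subset[1,n]$. There are finitely many such nodes, and they have length at most $n$.

\begin{lemma}\label{tsirelson}
Let $\theta$ be a tree.
\begin{enumerate}[(i)]
\item Suppose that $\gamma$ is an infinite branch of $\theta$. Let $x_1,\dots,x_k\in c_{00}$ have successive ranges, and suppose that, for each $i<k$, some $m\in A_\gamma$ satisfies $\max\operatorname{supp}x_i\leq m<\min\operatorname{supp}x_{i+1}$. Then
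$$\Big\|\sum_ix_i\Big\|_\theta\leq2\max_i\|x_i\|_\theta.$$
\item If $\theta$ is well-founded, then $E_\theta$ fails property $(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $A\in\cM_\theta$ be an initial segment of $A_\gamma$ which contains the given points $m$. Each $I\in\cI(A)$ meets the range of at most one $x_i$. By bimonotonicity and \eqref{implicit}, for every $f\in c_{00}$,
$$\Big\langle f,\sum_ix_i\Big\rangle\leq\max_i\|x_i\|_\theta\sum_{I\in\cI(A)}|If|_\theta\leq2|f|_\theta\max_i\|x_i\|_\theta.$$

(ii) A pointwise limit of sets $A_s$, with $s\in\theta$, is either of the same form or equal to $A_\gamma$ for an infinite branch $\gamma$. Since $\theta$ is well-founded, $\cM_\theta$ is therefore a compact family of finite sets.

\medskip
\textbf{Claim:} Let $(f_i)$ be a block sequence in the unit ball of $D_\theta$, with $\sum_nf_i(n)=0$ for all $i$. Then some convex combination of the $f_i$ has norm at most $2/3$.
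\medskip

For $A\in\cM_\theta$, let $\chi_i(A)=1$ if $A$ meets the range of $f_i$, and $\chi_i(A)=0$ otherwise. The functions $\chi_i$ are continuous and tend to $0$ pointwise, so they are weakly null in $C(\cM_\theta)$. By Mazur's theorem, there is a convex combination with $\sum_ia_i\chi_i\leq1/3$ on $\cM_\theta$. All singletons belong to $\cM_\theta$, so $a_i\leq1/3$ for each $i$. Let $g=\sum_ia_if_i$. At most two of the $f_i$ have a nonzero sum over a given interval, so $|g|_{\theta,0}\leq2/3$. For $A\in\cM_\theta$, we have $\sum_{I\in\cI(A)}|If_i|_\theta\leq1+\chi_i(A)$. Hence
$$\frac12\sum_{I\in\cI(A)}|Ig|_\theta\leq\frac12\Big(1+\frac13\Big)=\frac23,$$
and the claim follows from \eqref{implicit}.

We deduce that $E_\theta$ does not contain $c_0$. Otherwise, it has a normalized block sequence $(x_i)$ equivalent to the basis of $c_0$. Choose $f_i$ of norm one in $D_\theta$, supported in the range of $x_i$, with $\langle f_i,x_i\rangle=1$. Then $(f_i)$ is equivalent to the basis of $\ell_1$. Replacing it by normalized linear combinations of consecutive pairs, we may assume that $\sum_nf_i(n)=0$ for all $i$. Applied to the tails of $(f_i)$, the claim gives a convex block sequence with norms at most $2/3$. Iterating, we get convex combinations of the $f_i$ of norm at most $(2/3)^k$, for every $k$. This is impossible for a sequence equivalent to the basis of $\ell_1$.

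Next, the basis of $D_\theta$ is boundedly complete. Indeed, let $(f_i)$ be a block sequence with $|f_i|_\theta\geq\delta>0$. The set $\{\max\operatorname{supp}f_i: k\leq i<2k\}$ belongs to $\cM_\theta$, so $|\sum_{i\leq2k}f_i|_\theta\geq k\delta/2$. It follows that $E_\theta^*=D_\theta$. The vectors $e_1+\dots+e_n$ lie in the unit ball of $E_\theta$ and converge coordinatewise, so they form a weakly Cauchy sequence. They do not converge weakly, because the coordinates of an element of $E_\theta$ tend to $0$. On the other hand, in a space not containing $c_0$ every wuC series converges, by the Bessaga--Pe\l czy\'nski theorem. So $E_\theta$ fails property $(u)$.
\end{proof}

\subsection{Sums along the dyadic tree.}

Let $T$ be a tree on $\{0,1\}\times\N$, regarded as a set of pairs of finite sequences of equal length. For $\alpha\in\Delta$, let
$$T(\alpha)=\{s\in\N^{<\N}:\ (\alpha|_{|s|},s)\in T\},$$
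and write $\|\cdot\|_\alpha$ for the norm of $E_{T(\alpha)}$. Notice that
\begin{equation}\label{local}
\alpha|_n=\beta|_n\quad\Longrightarrow\quad\|\cdot\|_\alpha=\|\cdot\|_\beta\ \text{ on }\operatorname{span}\{e_1,\dots,e_n\}.
\end{equation}

Let $\DD$ be the set of nonempty finite sequences in $\{0,1\}$. Its $k$-th \emph{level} consists of the sequences of length $k$. For $x\in c_{00}(\DD)$ and $\alpha\in\Delta$, let $x^\alpha=\sum_nx(\alpha|_n)e_n$. Let $Q_k$ be the restriction to $[k,\infty)$ on $c_{00}$, and write $\alpha\succ u$ if $\alpha$ extends $u\in\DD$. Define
$$w_x(u)=\sup_{\alpha\succ u}\|Q_{|u|}x^\alpha\|_\alpha\qquad\text{and}\qquad\|x\|=\sup_{k\in\N}\sum_{|u|=k}w_x(u).$$
Let $X_T$ be the completion of $c_{00}(\DD)$ under this norm. This is a variant of the $\ell_1$-Baire sums used in \cite{Br}. The difference is that all segments start at the same level, as in J. Hagler's space \cite{Ha}. The levels form a bimonotone finite dimensional decomposition of $X_T$.

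\begin{prop}\label{sum}
The space $X_T$ has property $(u)$ if, and only if, $T(\alpha)$ is ill-founded for every $\alpha\in\Delta$. In this case, $X_T$ has the hereditary Dunford--Pettis property.
\end{prop}

\begin{proof}
By \eqref{local} and bimonotonicity, $\|x\|=\|x^\alpha\|_\alpha$ whenever $x$ is supported on the initial segments of $\alpha$. So $X_T$ contains every $E_{T(\alpha)}$. If some $T(\alpha)$ is well-founded, then $X_T$ fails property $(u)$, by Lemma \ref{tsirelson}(ii).

Suppose now that each $T(\alpha)$ has an infinite branch $\gamma(\alpha)$. Let $(z_n)$ be a normalized sequence in $c_{00}(\DD)$ supported on successive sets of levels. We will find a subsequence $(x_i)$ such that
\begin{equation}\label{twelve}
\Big\|\sum_ia_ix_i\Big\|\leq12\max_i|a_i|,\quad\text{for all }(a_i)\in c_{00}.
\end{equation}
Every normalized weakly null sequence has a subsequence which is a small perturbation of such a sequence $(z_n)$. So \eqref{twelve} gives the hereditary Dunford--Pettis property, and hence property $(u)$, by \cite{KO}.

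We may assume that $(w_{z_n})$ converges pointwise on $\DD$ to a function $w$. Then
$$w(u)=\max\{w(u\cat0),w(u\cat1)\}\qquad\text{and}\qquad\sum_{|u|=k}w(u)\leq1,$$
for all $u$ and $k$. Let $b(\alpha)=\lim_kw(\alpha|_k)$. By the first relation, this limit exists, and every $u\in\DD$ has an extension $\alpha$ with $b(\alpha)=w(u)$. By the second, $\sum_{\alpha\in\Delta}b(\alpha)\leq1$.

We choose the $x_i$ inductively. Let $l_0=0$, and let $l_i$ denote the highest level in the support of $x_i$. Given $l_{i-1}$, set
$$\eps_i=2^{-i-l_{i-1}}\qquad\text{and}\qquad B_i=\{\alpha\in\Delta: b(\alpha)\geq\eps_i\}.$$
The set $B_i$ is finite. Choose $r_i>l_{i-1}$ such that, for each $\alpha\in B_i$, we have $w(\alpha|_{r_i})\leq2b(\alpha)$ and the set $A_{\gamma(\alpha)}$ meets $[l_{i-1},r_i]$. Let $x_i$ be a term of $(z_n)$ which is supported above level $r_i$ and satisfies $w_{x_i}\leq w+\eps_i$ on level $r_i$. For $\beta\in\Delta$, there are then two cases.
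\begin{enumerate}[(a)]
\item If $\beta|_{r_i}=\alpha|_{r_i}$ for some $\alpha\in B_i$, then $\|x_i^\beta\|_\beta\leq3b(\alpha)$.
\item Otherwise $w(\beta|_{r_i})<\eps_i$, and so $\|x_i^\beta\|_\beta\leq2\eps_i$.
\end{enumerate}

Let $x=\sum_ia_ix_i$ be a finite sum with $|a_i|\leq1$, and fix a level $k$. Let $p$ be the least index with $l_p\geq k$. The terms with $i<p$ contribute nothing to $\sum_{|u|=k}w_x(u)$, and the term with $i=p$ contributes at most $1$. It remains to deal with $y=\sum_{i>p}a_ix_i$. Notice that $r_i>l_{i-1}\geq k$ for $i>p$.

Fix $u$ of length $k$ and $\beta\succ u$. The indices in case (b) contribute at most $\sum_{i>p}2\eps_i\leq2^{1-k}$ to $\|y^\beta\|_\beta$. To each index in case (a), assign one $\alpha\in B_i$ with $\beta|_{r_i}=\alpha|_{r_i}$. This $\alpha$ extends $u$. Let $G$ be the finite set of indices assigned to a given $\alpha$, and suppose that $G\neq\emptyset$. Its largest element $q$ contributes at most $3b(\alpha)$. The vectors $x_i$ with $i\in G\setminus\{q\}$ are supported below level $r_q$, where $\alpha$ and $\beta$ agree. By the choice of the $r_i$, their levels are separated by points of $A_{\gamma(\alpha)}$. So \eqref{local} and Lemma \ref{tsirelson}(i) give
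$$\Big\|\sum_{i\in G\setminus\{q\}}a_ix_i^\beta\Big\|_\beta=\Big\|\sum_{i\in G\setminus\{q\}}a_ix_i^\alpha\Big\|_\alpha\leq6b(\alpha).$$
Altogether,
$$w_y(u)\leq2^{1-k}+9\sum_{\alpha\succ u}b(\alpha).$$
Summing over the $2^k$ nodes of level $k$, we get $\sum_{|u|=k}w_y(u)\leq11$. This proves \eqref{twelve}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complexity}]
For the upper bound, notice that $X$ has property $(u)$ if, and only if, every weakly Cauchy sequence $(x_n)$ in $X$ has a convex block sequence $(z_n)$ such that $\sum_n(z_{n+1}-z_n)$ is wuC. This condition is clearly sufficient. For the converse, let $\sum_ky_k$ be given by property $(u)$, with partial sums $S_n$. By Mazur's theorem, $(x_n-S_n)$ has an absolutely summable convex block sequence. The differences of the corresponding convex blocks of $(S_n)$ form a wuC series, and so the same is true for $(x_n)$.

Thus $X\in\SB$ has property $(u)$ exactly when, for every sequence in $X$, either some functional in $B_{C(\Delta)^*}$ diverges along it, or it has a convex block sequence as above. A series is wuC if, and only if, its finite subsums are bounded, which is a Borel condition. So both alternatives are analytic, and the class is $\Pi^1_2$.

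For the lower bound, let $P\subset\Delta$ be a $\Pi^1_2$ set. There is an analytic $B\subset\Delta\times\Delta$ such that $\zeta\in P$ if, and only if, $(\zeta,\alpha)\in B$ for all $\alpha\in\Delta$. Write $B$ as the projection of the set of branches of a tree on $\{0,1\}\times\{0,1\}\times\N$, and let $T_\zeta$ be the section of this tree at $\zeta$. Then $\zeta\in P$ if, and only if, $T_\zeta(\alpha)$ is ill-founded for every $\alpha$. By Proposition \ref{sum},
$$\zeta\in P\quad\Longleftrightarrow\quad X_{T_\zeta}\text{ has property }(u).$$
For each $x\in c_{00}(\DD)$, the norm of $x$ in $X_{T_\zeta}$ depends on only finitely many coordinates of $\zeta$. A family of norms on $c_{00}$ which is pointwise Borel in the parameter is realized, up to isometry, by a Borel map into $\SB$ (see \cite{Ku1}, Section 2). So $P$ is Borel reducible to the class of spaces with property $(u)$.
\end{proof}

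\end{document}
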